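\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title{Sharp log-integrability of Rademacher Fourier series and\\
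smallest singular value of dilated Vandermonde matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how small a Fourier series with random signs can be on a set of given measure. Nazarov, Nishry and Sodin proved that such a series, normalized in $L^2$, has energy at least $\exp(-C\log^6(2/\mu(E)))$ on every subset $E$ of the product of the probability space and the circle. They showed that the power $6$ cannot be lowered below $2$, and left the optimal power open. We prove the inequality with the power $2$, in a stronger form that distinguishes the size of $E$ in the random variable from its size on the circle. The main tool is a lower bound for the minimum singular value of a randomly dilated Vandermonde matrix. It is expressed through the local complexity of the nodes, needs no separation, and loses only an exponential factor in the number of nodes. As consequences we obtain the optimal growth of the moments of $\log|f|$, an exponential tail for the logarithmic integral, and a large deviation estimate of Offord type for the zeros of Rademacher Taylor series. The inequality with the power $2$ also holds for Hadamard lacunary series, and it is again sharp.
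\end{abstract}

{\bf Keywords:} Rademacher Fourier series, logarithmic integrability, Vandermonde matrix, minimum singular value, polynomial interpolation, Tur\'an's lemma, lacunary series, random analytic functions

{\bf 2020 Math subject classification:} 42A61, 42A55, 42A05, 30B20, 15A18

\section{Introduction}

\subsection{Background}

Let $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. Let $\{\xi_k\}_{k\in\Z}$ be independent random signs on a probability space $(\Omega,\Prob)$, each equal to $\pm1$ with probability $1/2$. A {\it Rademacher Fourier series} is a function
\begin{equation}\label{eq:rad}
f(\omega,\theta)=\sum_{k\in\Z}\xi_k(\omega)\,a_k\,e(k\theta),
\qquad \sum_{k\in\Z}|a_k|^2=1,
\end{equation}
on $Q=\Omega\times\T$, where the $a_k\in\C$ are deterministic. We give $Q$ the product $\mu$ of $\Prob$ and Lebesgue measure. Khinchine's inequality controls the large values of $f$. This paper is about its small values. They govern $\log|f|$ and hence, through Jensen's formula, the zeros of random analytic functions.

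What is known about small values falls into three groups. (1) If the signs are replaced by Gaussian or Steinhaus variables, then $\log|f(\cdot,\theta)|$ can be estimated at each fixed $\theta$ \cite{Ullrich,Sodin}. This is impossible for signs, since $f(\cdot,\theta)$ may vanish with positive probability. (2) If $f$ has $n$ terms, the Tur\'an--Nazarov inequality \cite{Nazarov} applies to every realization, but its constant is exponential in $n$. (3) For arbitrary coefficients, Nazarov, Nishry and Sodin \cite{NNS} proved that every measurable $E\subset Q$ of positive measure satisfies
\begin{equation}\label{eq:NNS}
\int_E|f|^2\,d\mu\ \ge\ \exp\Big(-C\log^6\frac{2}{\mu(E)}\Big).
\end{equation}
It follows that $\|\log|f|\|_{L^p(Q)}\le Cp^6$. They used this to answer a question of Kahane \cite{Kahane} on the range of Rademacher Taylor series, and later to describe the zeros of such series \cite{NNS2}. They also gave an example showing that the power in \eqref{eq:NNS} must be at least $2$. We are not aware of any later improvement of the power $6$.

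We answer two questions. {\it (1) What is the optimal power of the logarithm in \eqref{eq:NNS}?} {\it (2) How likely is it that the logarithmic integral of one realization is very negative?}

Our starting point comes from super-resolution. Li and Liao \cite{LiLiao} bound the minimum singular value of a Vandermonde matrix by duality, using Lagrange polynomials with dilated factors. The cost of each node is then a product over its close neighbors only, which they call its {\it complexity}. The translates of a Fourier series along an arithmetic progression form a weighted Vandermonde system, and we apply their method to that system.

\subsection{Contributions}

The results are stated informally here, and precisely in Sections \ref{sec:vander}--\ref{sec:log}.

\begin{enumerate}[(1)]
\item Take any $N=2m+2$ distinct real nodes $\lambda_i$, and let $\rho_i$ be their complexities at resolution $1/h$. Theorem \ref{thm:vander} shows that for at least half of the dilations $t\in[0,h]$,
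\[
\sigma_{\min}\Big(\big[\rho_i\,e(kt\lambda_i)\big]_{1\le i\le N,\ 0\le k\le m}\Big)\ \ge\ e^{-21N}.
\]
Theorem \ref{thm:spectrum} deduces that a function whose translates are almost linearly dependent has its spectrum concentrated near a few frequencies.

\item Theorem \ref{thm:main} shows that if $E\subset\Omega'\times\T$ for an event $\Omega'$, then
\begin{equation}\label{eq:informal}
\int_E|f|^2\,d\mu\ \ge\ \exp\Big(-C\log\frac{2}{\mu(E)}\,\log\frac{2\Prob(\Omega')}{\mu(E)}\Big).
\end{equation}
Taking $\Omega'=\Omega$ gives \eqref{eq:NNS} with the optimal power $2$. The same inequality holds on $\T^d$ with a constant independent of $d$, and for Hadamard lacunary series. Proposition \ref{prop:upper} gives matching examples.

\item Corollary \ref{cor:log} shows that
\[
\|\log|f|\|_{L^p(Q)}\le Cp^2
\qquad\text{and}\qquad
\Prob\Big\{\int_\T\log|f|\,d\theta<-u\Big\}\le Ce^{-cu}.
\]
Both bounds are optimal up to the constants. The tail that follows from \eqref{eq:NNS} is $C\exp(-cu^{1/6})$. Corollary \ref{cor:zeros} turns the exponential tail into a large deviation estimate for zeros.
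\end{enumerate}

One way to read \eqref{eq:informal} is the following. Outside an event of probability $e^{-u}$, and on subsets of $\T$ of measure $\beta$, a Rademacher series obeys the Tur\'an--Nazarov inequality of a sum of $O(u+\log(1/\beta))$ exponentials, however many terms it has.

\subsection{Outline}

Section \ref{sec:vander} contains the estimates for Vandermonde matrices, Section \ref{sec:small} the main inequality, and Section \ref{sec:log} its consequences for logarithms and zeros. Each of these sections ends with a discussion of earlier work. Theorems and corollaries are proved in Appendix \ref{app:thm}, propositions in Appendix \ref{app:prop}, and lemmas in Appendix \ref{app:lem}.

The letters $C,c$ denote positive constants that may change from line to line. They are absolute, except that under Assumption \ref{ass:conc} they may depend on its parameter $K$. We have not tried to optimize them.

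\section{Minimum singular value of dilated Vandermonde matrices}\label{sec:vander}

\subsection{Lower bound without separation}

Let $\calP(m)$ be the space of algebraic polynomials of degree at most $m$. For $P\in\calP(m)$, let $\|P\|$ be the Euclidean norm of its coefficients, which equals the norm of $P(e(\cdot))$ in $L^2(\T)$.

\begin{definition}[Complexity]
Fix $h>0$ and put $d(x):=\min\{1,h|x|\}$. For a finite set $\Gamma\subset\R$ and $\lambda\in\R$, let
\[
\Theta_\Gamma(\lambda):=\prod_{\gamma\in\Gamma}d(\lambda-\gamma).
\]
Given distinct real nodes $\lambda_1,\dots,\lambda_N$, the {\it complexity} of $\lambda_i$ is
\[
\rho_i:=\prod_{j\ne i}\frac1{d(\lambda_i-\lambda_j)}
=\prod_{j\colon 0<|\lambda_i-\lambda_j|<1/h}\frac{1}{h|\lambda_i-\lambda_j|}.
\]
\end{definition}

Up to normalization, $\rho_i$ is the complexity defined in \cite{LiLiao}. The next theorem is proved in Appendix \ref{proof:vander}.

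\begin{theorem}\label{thm:vander}
Let $m\ge1$, $N=2m+2$ and $h>0$, and let $\lambda_1,\dots,\lambda_N$ be distinct real numbers. There is a measurable set $\calT\subset[0,h]$ with $|\calT|\ge h/2$ such that
\begin{equation}\label{eq:vander}
\|P\|^2\le e^{42N}\sum_{i=1}^N\rho_i^2\,\big|P(e(t\lambda_i))\big|^2
\qquad\text{for all } t\in\calT \text{ and } P\in\calP(m).
\end{equation}
Equivalently, the $N\times(m+1)$ matrix $[\rho_i\,e(kt\lambda_i)]$ has minimum singular value at least $e^{-21N}$ for $t\in\calT$.
\end{theorem}

\begin{remark}
It matters for our application that the loss is $e^{O(N)}$. A loss of $N^{O(N)}$ would leave an extra iterated logarithm in the exponent of \eqref{eq:informal}.
\end{remark}

\subsection{Approximate spectrum and interpolation within a clump}

Suppose a function has Fourier coefficients $a_k$. A linear combination of its translates by $0,t,\dots,mt$ has Fourier coefficients $a_kP(e(tk))$ for some $P\in\calP(m)$. So the hypothesis below, with $w_k=|a_k|^2$, says that these translates are almost dependent for every small $t$. The proof is in Appendix \ref{proof:spectrum}.

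\begin{theorem}\label{thm:spectrum}
Let $m\ge1$, $N=2m+2$, $h>0$ and $\delta\ge0$, and let $\{w_k\}_{k\in\Z}$ be nonnegative and summable. Assume that for every $t\in[0,h]$ there is $P_t\in\calP(m)$ with $\|P_t\|=1$ and
\[
\sum_{k\in\Z}w_k\,|P_t(e(tk))|^2\le\delta^2 .
\]
Then there is a set $\Gamma\subset\Z$ with $|\Gamma|\le 2m+1$ such that
\[
\sum_{k\in\Z}w_k\,\Theta_\Gamma(k)^2\le e^{43N}\delta^2 .
\]
\end{theorem}

The weight $\Theta_\Gamma(k)$ also controls how well the frequency $k$ can be replaced, on a short interval, by the frequencies of $\Gamma$ in its own clump. This is proved in Appendix \ref{proof:clump}.

\begin{proposition}\label{prop:clump}
Let $\Gamma\subset\Z$ be finite and $h,L>0$. For each $k\in\Z$ there is a linear combination $p_k$ of the functions $e(\gamma\,\cdot)$, with $\gamma\in\Gamma$ and $|k-\gamma|<1/h$, such that
\[
|e(ky)-p_k(y)|\le e^{2\pi L/h}\,\Theta_\Gamma(k)\qquad\text{for all } |y|\le L .
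\]
In particular, $p_k=0$ for all but finitely many $k$.
\end{proposition}

\subsection{Proof strategy by duality and interpolation}

If $\ell_i$ are the Lagrange polynomials of $m+1$ points $z_i$ on the unit circle, then $P=\sum_iP(z_i)\ell_i$ for all $P\in\calP(m)$. A bound on $\|\ell_i\|$ for each $i$ therefore gives a lower bound on a minimum singular value. We take $z_i=e(t\lambda_i)$. For random $t$, the distance $|z_i-z_j|$ is comparable to $d(\lambda_i-\lambda_j)$ in the logarithmic mean. Asking that one $t$ be good for all nodes at once would cost a union bound in every factor. We avoid this by starting with twice as many nodes as we need and interpolating only at the better half.

To deduce Theorem \ref{thm:spectrum}, we apply Theorem \ref{thm:vander} to random nodes. Their distribution is chosen so that the factor $\rho_i^2$ in \eqref{eq:vander} cancels.

\subsection{Related work on Vandermonde matrices}

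Estimates by products of distances between nodes go back to Gautschi \cite{Gautschi}. The dilated Lagrange factors, and the form of \eqref{eq:vander} as an $\ell^2$ sum weighted by complexities, are taken from \cite{LiLiao}. The corresponding theorem there uses deterministic dilations and assumes that the nodes form well separated clumps. Batenkov, Demanet, Goldman and Yomdin \cite{BDGY} choose one dilation by a measure argument so that it suits all nodes, with constants that are superexponential in the number of nodes.

Theorem \ref{thm:spectrum} is a version of the approximate spectrum lemma of \cite[Chapter 3]{Nazarov} and \cite{NNS}, where the weight $\Theta_\Gamma$ already appears. That lemma uses $m$ frequencies and loses a factor $m^{O(m)}$. Ours uses $2m+1$ frequencies and loses $e^{O(m)}$. The random choice of nodes in its proof is an analogue of volume sampling \cite{DRVW}.

\section{Small values of random and lacunary Fourier series}\label{sec:small}

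\subsection{Lower bound under a concentration model}

We treat random and lacunary series together. Let $(\Omega,\Prob)$ be any probability space, possibly a single point. Let $\Lambda\subset\Z\setminus\{0\}$, and let $\{\xi_k\}_{k\in\Lambda}$ be complex random variables with $|\xi_k|=1$. The functions
\[
\varphi_k(\omega,\theta):=\xi_k(\omega)e(k\theta),\qquad k\in\Lambda,
\]
are orthonormal in $L^2(Q)$. Their closed span $\calH$ is invariant under translation in $\theta$.

\begin{assumption}[Concentration model]\label{ass:conc}
There is $K\ge1$ such that, for every $r\ge1$ and all orthonormal $g_1,\dots,g_r\in\calH$,
\[
\mu\Big\{\sum_{i=1}^r|g_i|^2<\frac r2\Big\}\le 2e^{-r/K}.
\]
\end{assumption}

Appendix \ref{proof:examples} verifies this in the two cases that we need.

\begin{proposition}\label{prop:examples}
Assumption \ref{ass:conc} holds in the following cases.
\begin{enumerate}[(a)]
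\item $\xi_k=\eps_k\zeta_k$, where the $\eps_k$ are independent random signs, independent of the family $\{\zeta_k\}$, and $|\zeta_k|=1$. Here $\Lambda$ is arbitrary and $K$ is absolute.
\item $\xi_k=1$ and $\Lambda\subset\{\pm n_1,\pm n_2,\dots\}$, where the positive integers $n_j$ satisfy $n_{j+1}\ge qn_j$ with $q>1$. Here $K$ depends only on $q$.
\end{enumerate}
\end{proposition}

We allow an arbitrary random constant term. Given $a\in\ell^2(\Lambda)$ and a measurable $b\colon\Omega\to\C$, put
\begin{equation}\label{eq:F}
F(\omega,\theta):=b(\omega)+\sum_{k\in\Lambda}a_k\varphi_k(\omega,\theta),
\qquad
s(F)^2:=\essinf_{\omega}|b(\omega)|^2+\sum_{k\in\Lambda}|a_k|^2 .
\end{equation}
By Parseval's identity, $\int_\T|F(\omega,\theta)|^2d\theta\ge s(F)^2$ almost surely. Our main result is proved in Appendix \ref{proof:main}.

\begin{theorem}\label{thm:main}
Suppose Assumption \ref{ass:conc} holds, and let $F$ be as in \eqref{eq:F}. For every event $\Omega'$ and every measurable $E\subset\Omega'\times\T$ with $\mu(E)>0$,
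\begin{equation}\label{eq:main}
s(F)^2\le\exp\Big(C\log\frac{2}{\mu(E)}\,\log\frac{2\Prob(\Omega')}{\mu(E)}\Big)\int_E|F|^2\,d\mu,
\end{equation}
where $C$ depends only on $K$.
\end{theorem}

Appendix \ref{proof:cor} derives the following special cases.

\begin{corollary}\label{cor:main}
\begin{enumerate}[(a)]
\item If $f$ is as in \eqref{eq:rad}, $b\in L^\infty(\Omega)$ and $\|b\|_\infty<1$, then every measurable $E\subset Q$ of positive measure satisfies
\[
\int_E|f-b|^2\,d\mu\ge(1-\|b\|_\infty)^2\exp\Big(-C\log^2\frac2{\mu(E)}\Big).
\]
\item Inequality \eqref{eq:informal} holds for $f(\omega,y)=\sum_{k\in\Z^d}\xi_k(\omega)a_ke(k\cdot y)$ and $E\subset\Omega'\times\T^d$, where the $\xi_k$ are independent random signs and $\|a\|_2=1$. The constant does not depend on $d$.
\item If the spectrum of $f\in L^2(\T)$ lies in $\{0,\pm n_1,\pm n_2,\dots\}$ and $n_{j+1}\ge qn_j$ with $q>1$, then every measurable $E\subset\T$ of positive measure satisfies
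\[
\int_\T|f|^2\,d\theta\le\exp\Big(C_q\log^2\frac2{|E|}\Big)\int_E|f|^2\,d\theta .
\]
\end{enumerate}
\end{corollary}

\subsection{Upper bound for the energy}

The next proposition, proved in Appendix \ref{proof:upper}, shows that only the constants can be improved. Part (a) is essentially the example of \cite{NNS}.

\begin{proposition}\label{prop:upper}
Let $n\ge4$ be an integer.
\begin{enumerate}[(a)]
\item There are a series \eqref{eq:rad} and an event $\Omega'$ of probability $2^{-n-1}$ with the following properties. On $\Omega'$ we have $\int_\T\log|f|\,d\theta\le-(n/2)\log2$. For every $0<\beta\le1/10$ there is an arc $I$ of length $\beta$ such that $|f|^2\le\beta^n$ on $\Omega'\times I$.
\item There is $f\in L^2(\T)$ of unit norm, with spectrum in $\{1,2,4,\dots,2^n\}$, such that $|f(\theta)|\le e^{2\pi}\sqrt{n+1}\;2^{-n^2}$ whenever $|\theta|\le4^{-n}$.
\end{enumerate}
\end{proposition}

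In part (a), take $E=\Omega'\times I$ with $2^{-n}\le\beta\le1/10$. The product of the two logarithms in \eqref{eq:main} is then comparable to $n\log(1/\beta)$, so \eqref{eq:main} is sharp throughout this range. The choice $\beta=2^{-n}$ shows that the power $2$ in Corollary \ref{cor:main}(a) is optimal. Part (b) does the same for Corollary \ref{cor:main}(c).

\subsection{Proof strategy by spreading}

We enlarge the set on which $F$ is small until it contains whole circles. Each step multiplies the measure by a fixed factor, at a cost that is polynomial in $1/\mu(E)$. The precise statement is proved in Appendix \ref{proof:spread}.

\begin{proposition}[Spreading]\label{prop:spread}
Under the hypotheses of Theorem \ref{thm:main}, there are $\eta,C_1>0$, depending only on $K$, such that at least one of the following holds.
\begin{enumerate}[(a)]
\item $s(F)^2\le(2/\mu(E))^{C_1}\int_E|F|^2\,d\mu$.
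\item There is a measurable $E'\subset\Omega'\times\T$ such that
\[
\mu(E')\ge\Big(1+\frac\eta2\Big)\mu(E)
\qquad\text{and}\qquad
\int_{E'}|F|^2\,d\mu\le\Big(\frac2{\mu(E)}\Big)^{C_1}\int_E|F|^2\,d\mu .
\]
\end{enumerate}
\end{proposition}

Let $m$ be a large multiple of $\log(2/\mu(E))$. We first find a scale at which half of $E$ lies in arcs that it almost fills. At that scale, most of $m$ equally spaced translates of $F$ are small on a common set, and Assumption \ref{ass:conc} forces them to be almost dependent. By Theorem \ref{thm:spectrum} and Proposition \ref{prop:clump}, $F$ is then close to a sum of $O(m)$ exponentials on each arc of that scale. The Tur\'an--Nazarov inequality carries the smallness from $E$ to every shorter arc in which $E$ has density at least $1/4$.

\subsection{Related work on small values}

The passage from translates to an approximate spectrum, then to local approximation, and then to spreading is due to Nazarov \cite[Chapter 3]{Nazarov}. It was adapted to random signs in \cite{NNS}, and we follow that plan. Writing $\mathcal L=\log(2/\mu(E))$, we gain four powers of $\mathcal L$ from three changes.

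First, \cite{NNS} uses about $\mathcal L^2$ translates, a number that comes from a Hilbert--Schmidt estimate. Assumption \ref{ass:conc} allows us to use $O(\mathcal L)$. Second, there all the translates must lie in $E$, so a step with $m$ translates increases the measure by a proportion of order $1/m$. We let a fixed fraction of them miss $E$, and combine this with a Calder\'on--Zygmund stopping time, so that a step gains a fixed proportion. Third, a step costs $e^{O(m\mathcal L)}$ in \cite{NNS} and $e^{O(m)}$ here. This is where Section \ref{sec:vander} is needed.

For Hadamard lacunary series, Corollary \ref{cor:main}(c) with an unspecified dependence on $E$ is due to Zygmund \cite[Chapter V]{Zygmund}. Nazarov proved the integrability of all powers of $\log|f|$ for such series in an unpublished manuscript \cite{Nazarov2}. In \cite{Nazarov} he treated the larger class of spectra in which each nonzero integer has boundedly many representations as a difference. We make no claim about that class.

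\section{Logarithmic integrals and zeros}\label{sec:log}

\subsection{Distribution of the logarithm}

The second logarithm in \eqref{eq:main} sees only the relative measure of $E$ in $\Omega'\times\T$. This gives an estimate for individual realizations, proved in Appendix \ref{proof:real}.

\begin{theorem}\label{thm:real}
Suppose Assumption \ref{ass:conc} holds, and let $F$ be as in \eqref{eq:F} with $s(F)>0$. For each $u\ge1$, with probability at least $1-e^{-u}$,
\[
\Big|\Big\{\theta\in\T\colon|F(\omega,\theta)|<s(F)\,e^{-Cj(u+j)}\Big\}\Big|<2^{-j}
\qquad\text{for all integers } j\ge1 .
\]
\end{theorem}

\begin{corollary}\label{cor:log}
Let $f$ be as in \eqref{eq:rad}, and let $b\in L^\infty(\Omega)$ with $\|b\|_\infty\le1/2$. For all $p,u\ge1$,
\begin{equation}\label{eq:Lp}
\Prob\Big\{\big\|\log|f-b|\big\|_{L^p(\T)}>Cp(u+p)\Big\}\le e^{-u}.
\end{equation}
Consequently,
\[
\big\|\log|f-b|\big\|_{L^p(Q)}\le Cp^2
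\qquad\text{and}\qquad
\Prob\Big\{\int_\T\log|f-b|\,d\theta<-u\Big\}\le Ce^{-cu}.
\]
\end{corollary}

\begin{remark}
Proposition \ref{prop:upper}(a) shows that the exponential tail is optimal. With $\beta=2^{-n}$ it also gives $\|\log|f|\|_{L^n(Q)}\ge cn^2$, so the moment bound is optimal as well.
\end{remark}

\subsection{Zeros of Rademacher Taylor series}

Let $G(z)=\sum_{k\ge0}\xi_ka_kz^k$, with independent random signs $\xi_k$, be a nonzero series that converges for $|z|<R$. Put $\sigma(r)^2:=\sum_k|a_k|^2r^{2k}$. For a real $C^2$ function $\phi$ with compact support in $\{|z|<R\}$, define
\[
\|\phi\|_*:=\int_0^R\big\|\Delta\phi(re(\cdot))\big\|_{L^2(\T)}\,r\,dr .
\]

\begin{corollary}\label{cor:zeros}
Count zeros with multiplicity, and let $dA$ be area measure. For all $u>0$,
\[
\Prob\Big\{\Big|\sum_{G(z)=0}\phi(z)-\frac1{2\pi}\int\Delta\phi(z)\log\sigma(|z|)\,dA(z)\Big|>u\,\|\phi\|_*\Big\}\le2e^{-cu}.
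\]
The constant $c$ is absolute. In particular, it does not depend on the coefficients $a_k$.
\end{corollary}

Both corollaries are proved in Appendix \ref{proof:logcor}.

\subsection{Related work on random analytic functions}

Large deviation estimates for zeros go back to Offord \cite{Offord}. For Gaussian analytic functions, Sodin \cite{Sodin} proved an exponential bound with $\|\Delta\phi\|_{L^1}$ in place of $\|\phi\|_*$, and the deduction of Corollary \ref{cor:zeros} from a bound on $\log|f|$ follows the same idea. The Gaussian proof works one point at a time. With signs one has to average over circles, which explains the mixed norm. The zeros of Rademacher Taylor series with arbitrary coefficients are studied in \cite{NNS2} on the basis of \eqref{eq:NNS}, which yields a stretched exponential tail in Corollary \ref{cor:zeros}.

\appendix

\section{Proof of theorems and corollaries}\label{app:thm}

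\subsection{Proof of Theorem \ref{thm:vander}}\label{proof:vander}

\begin{proof}
For $x\ne0$ and $t\in[0,h]$, put
\[
Y_x(t):=\log\frac{2\pi d(x)}{|e(tx)-1|}\in[0,\infty].
\]
This is nonnegative because $|e(tx)-1|\le\min\{2,2\pi h|x|\}\le2\pi d(x)$. We claim that
\begin{equation}\label{eq:meanY}
\frac1h\int_0^hY_x(t)\,dt\le5 .
\end{equation}
Recall that $|e(v)-1|\ge4|v|_\T$, where $|v|_\T$ is the distance from $v$ to $\Z$. If $h|x|\le1/2$, then $Y_x(t)\le\log(\pi h/(2t))$, whose mean is $1+\log(\pi/2)$. If $h|x|>1/2$, then $Y_x(t)\le\log(\pi/(2|tx|_\T))$. The positive function $v\mapsto\log(\pi/(2|v|_\T))$ has mean $1+\log\pi$ on each interval $[l/2,(l+1)/2]$ with $l\in\Z$. The interval $[0,h|x|]$ is covered by such intervals of total length at most $2h|x|$. So the mean of $Y_x$ is at most $2(1+\log\pi)<5$, and \eqref{eq:meanY} follows.

Let $Z_i:=\sum_{j\ne i}Y_{\lambda_i-\lambda_j}$, and define
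\[
\calT:=\Big\{t\in[0,h]\colon\sum_{i=1}^NZ_i(t)\le10N^2\Big\}.
\]
By \eqref{eq:meanY} and Markov's inequality, $|\calT|\ge h/2$.

Fix $t\in\calT$ and write $z_i=e(t\lambda_i)$. These points are distinct, since every $Z_i(t)$ is finite. Fewer than $N/2$ indices have $Z_i(t)>20N$. Hence there is a set $J$ of $m+1$ indices with $Z_i(t)\le20N$ for all $i\in J$. For $i\in J$, consider the Lagrange polynomial
\[
\ell_i(z):=\prod_{j\in J\setminus\{i\}}\frac{z-z_j}{z_i-z_j}.
\]
Every ratio $2/|z_i-z_j|$ is at least $1$. Therefore, for $|z|=1$,
\[
|\ell_i(z)|\le\prod_{j\in J\setminus\{i\}}\frac2{|z_i-z_j|}
\le\prod_{j\ne i}\frac{2}{|z_i-z_j|}
=\pi^{-(N-1)}e^{Z_i(t)}\rho_i\le e^{20N}\rho_i .
\]
Each $P\in\calP(m)$ equals $\sum_{i\in J}P(z_i)\ell_i$. By the triangle and Cauchy--Schwarz inequalities,
\[
\|P\|^2\le Ne^{40N}\sum_{i\in J}\rho_i^2|P(z_i)|^2,
\]
which implies \eqref{eq:vander}.
\end{proof}

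\subsection{Proof of Theorem \ref{thm:spectrum}}\label{proof:spectrum}

\begin{proof}
If fewer than $N$ of the $w_k$ are positive, let $\Gamma$ be the set of those indices. The sum to be estimated is then zero. So assume that at least $N$ are positive. For $\lambda=(\lambda_1,\dots,\lambda_n)\in\Z^n$, put
\[
W(\lambda):=\prod_{i<j}d(\lambda_i-\lambda_j)^2,\qquad
w(\lambda):=\prod_{i=1}^nw_{\lambda_i},\qquad
V_n:=\sum_{\lambda\in\Z^n}W(\lambda)w(\lambda).
\]
Both $V_{N-1}$ and $V_N$ are finite and positive. Only tuples with distinct entries contribute to them.

For $\lambda\in\Z^N$ with distinct entries, let $\calT(\lambda)$ be the set given by Theorem \ref{thm:vander}. Since $|\calT(\lambda)|\ge h/2$, Fubini's theorem gives one $t\in[0,h]$ for which
\[
\sum_{\lambda\colon t\in\calT(\lambda)}W(\lambda)w(\lambda)\ge\frac{V_N}2 .
\]
Let $\lambda^{(i)}$ be the tuple $\lambda$ with its $i$-th entry deleted. Then $W(\lambda)\rho_i^2=W(\lambda^{(i)})$. If $t\in\calT(\lambda)$, we apply \eqref{eq:vander} to $P_t$ and multiply by $W(\lambda)$ to get
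\[
W(\lambda)\le e^{42N}\sum_{i=1}^NW(\lambda^{(i)})\,|P_t(e(t\lambda_i))|^2 .
\]
Multiply by $w(\lambda)$, sum over these tuples, and extend the sum on the right to all of $\Z^N$. Each of the $N$ resulting sums factors, and we obtain
\[
\frac{V_N}2\le Ne^{42N}\,V_{N-1}\sum_{k\in\Z}w_k|P_t(e(tk))|^2\le Ne^{42N}\,V_{N-1}\,\delta^2 .
\]
On the other hand, summing over the last entry first gives
\[
V_N=\sum_{\gamma\in\Z^{N-1}}W(\gamma)w(\gamma)\sum_{k\in\Z}w_k\prod_{j=1}^{N-1}d(k-\gamma_j)^2 .
\]
Thus $V_N/V_{N-1}$ is a weighted average of the inner sums. For some $\gamma$ with distinct entries, the inner sum is at most $2Ne^{42N}\delta^2\le e^{43N}\delta^2$. Let $\Gamma$ be the set of its entries.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{proof:main}

\begin{proof}
Put $E_0=E$ and apply Proposition \ref{prop:spread} repeatedly. If alternative (a) fails for $E_j$, let $E_{j+1}$ be the set given by alternative (b). All these sets lie in $\Omega'\times\T$, so
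\[
(1+\eta/2)^j\mu(E)\le\mu(E_j)\le\Prob(\Omega').
\]
Hence alternative (a) holds for some $E_n$ with $n\le\log(\Prob(\Omega')/\mu(E))/\log(1+\eta/2)$. Since $\mu(E_j)\ge\mu(E)$ for every $j$, we get
\[
s(F)^2\le\Big(\frac2{\mu(E)}\Big)^{C_1(n+1)}\int_E|F|^2\,d\mu .
\]
Finally, $n+1\le C\log(2\Prob(\Omega')/\mu(E))$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:main}}\label{proof:cor}

\begin{proof}
(a) The function $F=f-b$ has the form \eqref{eq:F}, with constant term $\xi_0a_0-b$. The triangle inequality in $\ell^2$ gives $s(F)\ge1-\|b\|_\infty$. Apply Proposition \ref{prop:examples}(a) and Theorem \ref{thm:main} with $\Omega'=\Omega$. For $b=0$ and general $\Omega'$, the same argument gives \eqref{eq:informal}.

(b) By convergence in $L^2$, we may assume that $a$ has finite support. Choose $v\in\Z^d$ so that $k\mapsto k\cdot v$ is injective on the union of this support and $\{0\}$. On the probability space $\Omega\times\T^d$, consider
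\[
F((\omega,y),\theta):=f(\omega,y+\theta v)=\sum_k\xi_k(\omega)e(k\cdot y)\,a_k\,e((k\cdot v)\theta).
\]
Proposition \ref{prop:examples}(a) applies with the factors $e(k\cdot y)$ in the role of $\zeta$, and $s(F)=1$. The map $(\omega,y,\theta)\mapsto(\omega,y+\theta v)$ preserves measure. Apply Theorem \ref{thm:main} to the preimage of $E$, which lies in $(\Omega'\times\T^d)\times\T$.

(c) Take $\Omega$ to be a point, so that $s(f)=\|f\|_{L^2(\T)}$. Apply Proposition \ref{prop:examples}(b) and Theorem \ref{thm:main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:real}}\label{proof:real}

\begin{proof}
Normalize so that $s(F)=1$. Let $C_2$ be the constant in \eqref{eq:main}, and put $\delta_j:=\exp(-4C_2j(u+j))$. Let $\Omega_j$ be the event that $|\{\theta\colon|F|<\delta_j\}|\ge2^{-j}$. It suffices to show that $\Prob(\Omega_j)\le2^{-j}e^{-u}$ for each $j\ge1$.

Suppose this fails, and let $E:=(\Omega_j\times\T)\cap\{|F|<\delta_j\}$. Then $\mu(E)\ge2^{-j}\Prob(\Omega_j)\ge4^{-j}e^{-u}$. Hence
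\[
\log\frac2{\mu(E)}\le3(u+j)
\qquad\text{and}\qquad
\log\frac{2\Prob(\Omega_j)}{\mu(E)}\le2j .
\]
Theorem \ref{thm:main} now gives $1\le\exp(6C_2j(u+j))\,\delta_j^2<1$, a contradiction.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:log} and \ref{cor:zeros}}\label{proof:logcor}

\begin{proof}[Proof of Corollary \ref{cor:log}]
Let $F=f-b$. Then $s(F)\ge1/2$, and $\|F(\omega,\cdot)\|_{L^2(\T)}\le3/2$ almost surely. Since $\log^+y\le(p/2)y^{2/p}$, we have $\|\log^+|F|\|_{L^p(\T)}\le2p$.

On the event in Theorem \ref{thm:real}, the decreasing rearrangement of $\log^+(1/|F|)$ is at most $Cj(u+j)$ on $[2^{-j},2^{-j+1})$. Using $\sum_{j\ge1}2^{-j}j^p\le(Cp)^p$, for the exponents $p$ and $2p$, we obtain
\[
\big\|\log^+(1/|F|)\big\|_{L^p(\T)}\le C\Big(\sum_{j\ge1}2^{-j}\,j^p(u+j)^p\Big)^{1/p}\le Cp(u+p).
\]
This proves \eqref{eq:Lp}. The case $p=1$ gives the tail of the logarithmic integral. Integrating \eqref{eq:Lp} in $u$ gives $\Exp\|\log|F|\|_{L^p(\T)}^p\le(Cp^2)^p$, which is the moment bound.
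\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
We may assume that $\|\phi\|_*>0$. For $0<r<R$, the function $f_r(\theta):=G(re(\theta))/\sigma(r)$ has the form \eqref{eq:rad}. Put $X_r:=\|\log|f_r|\|_{L^2(\T)}$. By \eqref{eq:Lp} with $p=2$, there is an absolute $c>0$ such that $\Exp e^{cX_r}\le2$ for all $r$.

Let $D$ be the difference inside the absolute value in the statement. The counting measure of the zeros of $G$ is $(2\pi)^{-1}\Delta\log|G|$. Therefore
\[
|D|=\Big|\int_0^R\!\!\int_\T\Delta\phi(re(\theta))\log|f_r(\theta)|\,d\theta\,r\,dr\Big|
\le\int_0^RX_r\,\big\|\Delta\phi(re(\cdot))\big\|_{L^2(\T)}\,r\,dr .
\]
So $|D|/\|\phi\|_*$ is bounded by an average of the $X_r$. Jensen's inequality gives $\Exp\exp(c|D|/\|\phi\|_*)\le2$, and Markov's inequality completes the proof.
\end{proof}

\section{Proof of propositions}\label{app:prop}

\subsection{Proof of Proposition \ref{prop:clump}}\label{proof:clump}

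\begin{proof}
Let $\Gamma_k:=\{\gamma\in\Gamma\colon|k-\gamma|<1/h\}$ and $n:=|\Gamma_k|$. If $n=0$, then $\Theta_\Gamma(k)=1$ and we take $p_k=0$. Otherwise, interpolate the function $\lambda\mapsto e(\lambda y)$ at the nodes $\Gamma_k$ and evaluate the interpolant at $\lambda=k$. That is, put
\[
p_k(y):=\sum_{\gamma\in\Gamma_k}e(\gamma y)\prod_{\gamma'\in\Gamma_k\setminus\{\gamma\}}\frac{k-\gamma'}{\gamma-\gamma'} .
\]
The error is $\prod_{\gamma\in\Gamma_k}(k-\gamma)$ times a divided difference of order $n$. By the Hermite--Genocchi formula, this divided difference is $1/n!$ times an average of the $n$-th derivative in $\lambda$, and that derivative has modulus $(2\pi|y|)^n$. Hence, for $|y|\le L$,
\[
|e(ky)-p_k(y)|\le\frac{(2\pi L/h)^n}{n!}\prod_{\gamma\in\Gamma_k}h|k-\gamma|\le e^{2\pi L/h}\,\Theta_\Gamma(k).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:examples}}\label{proof:examples}

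We use the Hanson--Wright inequality \cite[Theorem 1.1]{RV}. If $\eps$ is a vector of independent random signs and $B$ is a real matrix, then for $u>0$,
\begin{equation}\label{eq:HW}
\Prob\{|\eps^TB\eps-\tr B|>u\}\le2\exp\Big(-c\min\Big\{\frac{u^2}{\|B\|_F^2},\frac u{\|B\|}\Big\}\Big).
\end{equation}
Here $\|B\|_F$ is the Frobenius norm and $\|B\|$ is the operator norm. Integrating in $u$ gives
\begin{equation}\label{eq:HW2}
\big(\Exp|\eps^TB\eps-\tr B|^p\big)^{1/p}\le C\big(\sqrt p\,\|B\|_F+p\|B\|\big),\qquad p\ge2 .
\end{equation}
Both inequalities hold for Hermitian $B$ as well, since replacing $B$ by its real part preserves the quadratic form and the trace, and increases neither norm. We also use the classical inequality for lacunary series \cite[Chapter V, \S8]{Zygmund}: if the nonzero integers $\nu_j$ satisfy $|\nu_{j+1}|\ge3|\nu_j|$, then
\begin{equation}\label{eq:Zyg}
\Big\|\sum_jc_je(\nu_j\,\cdot)\Big\|_{L^p(\T)}\le C\sqrt p\,\Big(\sum_j|c_j|^2\Big)^{1/2},\qquad p\ge2 .
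\end{equation}

\begin{proof}
By truncation and the Gram--Schmidt process, the $g_i$ are limits in $L^2(Q)$ of orthonormal finite sums. The inequality that defines the set in Assumption \ref{ass:conc} is strict, so the required bound passes to the limit. We may therefore assume that $g_i=\sum_\lambda a_{i\lambda}\varphi_\lambda$ is a finite sum. The matrix $M_{\lambda\lambda'}:=\sum_ia_{i\lambda}\overline{a_{i\lambda'}}$ is an orthogonal projection of rank $r$, and
\[
\sum_{i=1}^r|g_i|^2=\sum_{\lambda,\lambda'}M_{\lambda\lambda'}\,\varphi_\lambda\overline{\varphi_{\lambda'}} .
\]

(a) Fix $\theta$ and condition on $\{\zeta_k\}$. The right side is $\eps^TB\eps$, where $B$ is unitarily equivalent to $M$. Thus $\tr B=\|B\|_F^2=r$ and $\|B\|=1$. Apply \eqref{eq:HW} with $u=r/2$, and integrate over $\theta$ and $\{\zeta_k\}$.

(b) Now $\sum_i|g_i|^2=r+X$, where $X(\theta):=\sum_{\lambda\ne\lambda'}M_{\lambda\lambda'}e((\lambda-\lambda')\theta)$. Call $j$ the index of the frequencies $\pm n_j$. For a set $\calS$ of pairs of indices, let $X[\calS]$ be the part of $X$ in which the indices of $(\lambda,\lambda')$ form a pair in $\calS$. Fix an integer $l\ge1$ with $q^l(1-1/q)\ge6$, and let $p\ge2$. Norms below are taken in $L^p(\T)$.

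{\it Nearby indices.} Suppose that $|j-j'|\le2l$ for all $(j,j')\in\calS$. Group the terms of $X[\calS]$ by the signs of $\lambda$ and $\lambda'$, by $j-j'$, and by the residue of $j_*:=\max\{j,j'\}$ modulo $l$. There are $O(l^2)$ groups. Within a group, $j_*$ determines the term, and
\[
(1-1/q)\,n_{j_*}\le|\lambda-\lambda'|\le2n_{j_*}.
\]
So the moduli of consecutive frequencies in a group have ratio at least $3$. By \eqref{eq:Zyg} and $\|M\|_F=\sqrt r$,
\begin{equation}\label{eq:near}
\|X[\calS]\|_p\le C_q\sqrt{pr}.
\end{equation}

{\it Separated indices.} Let $S$ be a finite set of indices whose mutual distances are at least $l$. Put $X_S:=X[\{(j,j')\in S^2\colon j\ne j'\}]$. Given signs $\eps=(\eps_j)_{j\in S}$, let $X_S^\eps$ be obtained from $X_S$ by multiplying each term by $\eps_j\eps_{j'}$. Since $q^l\ge3$, the Riesz product
\[
R_\eps(\theta):=\prod_{j\in S}\big(1+\eps_j\cos2\pi n_j\theta\big)
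\]
is a probability density, and its Fourier coefficient at $\pm n_j\pm n_{j'}$ is $\eps_j\eps_{j'}/4$ for distinct $j,j'\in S$. Hence $X_S=4R_\eps*X_S^\eps$, and $\|X_S\|_p\le4\|X_S^\eps\|_p$ for every $\eps$.

For fixed $\theta$, we have $X_S^\eps(\theta)=\eps^TB\eps-\tr B$ with $B=V^*MV$. Here column $j\in S$ of $V$ has the entries $e(-\lambda\theta)$ in the rows $\lambda=\pm n_j$, and zeros elsewhere. Since $\|V\|^2\le2$, we have $\|B\|\le2$ and $\|B\|_F\le2\sqrt r$. Averaging $\|X_S^\eps\|_p^p$ over $\eps$ and using \eqref{eq:HW2}, we get
\begin{equation}\label{eq:far}
\|X_S\|_p\le C(\sqrt{pr}+p).
\end{equation}

{\it Conclusion.} Mark each integer independently with probability $1/2$. Let $S$ consist of those indices occurring in $X$ that are marked and have no other marked integer at distance less than $l$. Each such index lies in $S$ with probability $\kappa:=2^{1-2l}$, and these events are independent for two indices at distance more than $2l$. Therefore
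\[
X[\{|j-j'|>2l\}]=\kappa^{-2}\,\Exp\Big(X_S-X\big[\{(j,j')\in S^2\colon0<|j-j'|\le2l\}\big]\Big).
\]
Together with \eqref{eq:near} and \eqref{eq:far}, this gives $\|X\|_p\le C_q(\sqrt{pr}+p)$.

Choose $K'=K'(q)\ge1$ so large that this bound is at most $r/(2e)$ when $p=r/K'$. If $r\ge2K'$, Markov's inequality gives $|\{|X|>r/2\}|\le e^{-r/K'}$. If $r<2K'$, then $2e^{-r/(3K')}>1$. So the assumption holds with $K=3K'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}\label{proof:upper}

\begin{proof}
(a) Let $c_n:=\binom{2n}n^{-1/2}\le2^{-n/2}$. Put $a_k:=c_n\binom nk$ for $0\le k\le n$, and $a_k:=0$ otherwise. Then $\|a\|_2=1$. On the event $\Omega':=\{\xi_0=\dots=\xi_n=1\}$ we have $f=c_n(1+e(\theta))^n$, so $\int_\T\log|f|\,d\theta=\log c_n$. If $|\theta-1/2|\le\beta/2$, then $|1+e(\theta)|\le\pi\beta$. Hence $|f|^2\le(\pi^2\beta^2)^n\le\beta^n$ there.

(b) Choose a unit vector of $n+1$ coefficients that satisfies the $n$ linear equations $f(0)=\dots=f^{(n-1)}(0)=0$. Since $|f^{(n)}|\le\sqrt{n+1}\,(2\pi2^n)^n$, Taylor's formula gives $|f(\theta)|\le\sqrt{n+1}\,(2\pi2^n|\theta|)^n/n!$. Finally, $(2\pi)^n/n!\le e^{2\pi}$.
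\end{proof}

\subsection{Proof of Proposition \ref{prop:spread}}\label{proof:spread}

A {\it dyadic arc} is a set $[i2^{-j},(i+1)2^{-j})\subset\T$ with $j\ge0$. Thus $\T$ itself is a dyadic arc. The fiber of a set $A\subset Q$ over $\omega$ is denoted by $A_\omega$. For $x=(\omega,\theta)\in Q$ we write $x+t=(\omega,\theta+t)$. Fix $\eta\in(0,1/8]$, depending only on $K$, such that
\begin{equation}\label{eq:eta}
4\eta\log\frac e{4\eta}\le\frac1{8K},
\end{equation}
and set
\begin{equation}\label{eq:m}
m:=\Big\lceil8K\log\frac{16}{\mu(E)}\Big\rceil,\qquad
\mathcal E:=\int_E|F|^2\,d\mu .
\end{equation}
We may assume that $\mathcal E<\infty$. Note that $m\ge22$ and $m\le C\log(2/\mu(E))$. The following three lemmas are proved in Appendix \ref{app:lem}.

\begin{lemma}\label{lem:annih}
Let $\tau=2^{-j}$ with $j\ge0$. Let $U\subset Q$ be a measurable set whose fibers are unions of dyadic arcs of length $\tau$. Assume that $\mu(U)\ge\mu(E)/2$ and $\mu(U\setminus E)\le\eta\mu(U)$. Then for every $t\in[0,\eta\tau/m]$ there is $P\in\calP(m)$ with $\|P\|=1$ and
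\[
\sum_{k\in\Lambda}|a_k|^2|P(e(tk))|^2\le e^m\mathcal E .
\]
\end{lemma}

\begin{lemma}\label{lem:local}
Let $h>0$, let $L=2^{-j}$ with $j\ge0$, and let $\Gamma\subset\Z$ be a finite set containing $0$. For each $\omega$ and each dyadic arc $I$ of length $L$, subtract from $F(\omega,\cdot)$ its orthogonal projection in $L^2(I)$ onto the span of $\{e(\gamma\,\cdot)\}_{\gamma\in\Gamma}$. The resulting function $R$ on $Q$ satisfies
\[
\int_Q|R|^2\,d\mu\le2e^{4\pi L/h}\sum_{k\in\Lambda}|a_k|^2\,\Theta_\Gamma(k)^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:turan}
Let $p$ be a linear combination of at most $n$ exponentials $e(\gamma\,\cdot)$ with $\gamma\in\R$, where $n\ge1$. If $J$ is an interval and $S\subset J$ is measurable with $|S|\ge|J|/4$, then $\int_J|p|^2\le e^{Cn}\int_S|p|^2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
{\it Step 1: the scale.} Call a dyadic arc $J$ {\it solid} for $\omega$ if $|E_\omega\cap J|\ge(1-\eta)|J|$. For $x=(\omega,\theta)$, let $\ell(x)$ be the length of the largest solid arc that contains $\theta$, and put $\ell(x)=0$ if there is none. The function $\ell$ is measurable. By the Lebesgue density theorem, it is positive almost everywhere on $E$. So there is a largest $\tau\in\{1,1/2,1/4,\dots\}$ such that
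\[
\mu(E\cap\{\ell\ge\tau\})\ge\frac{\mu(E)}2 .
\]
Let $U:=\{\ell\ge\tau\}$. Each fiber of $U$ is a disjoint union of maximal solid arcs, all of length at least $\tau$. Hence $U$ satisfies the hypotheses of Lemma \ref{lem:annih}.

{\it Step 2: local approximation.} Put $h:=\eta\tau/m$ and $L:=\min\{2\tau,1\}$, so that $L/h\le2m/\eta$. By Lemma \ref{lem:annih}, Theorem \ref{thm:spectrum} applies with $w_k=|a_k|^2$ and $\delta^2=e^m\mathcal E$. Add $0$ to the set $\Gamma$ that it provides. This can only decrease $\Theta_\Gamma$, and now $|\Gamma|\le2m+2$. Lemma \ref{lem:local} gives
\begin{equation}\label{eq:R}
\int_Q|R|^2\,d\mu\le2e^{8\pi m/\eta}\,e^{43(2m+2)}\,e^m\mathcal E\le e^{Cm}\mathcal E .
\end{equation}

{\it Step 3: filling arcs.} Let $J$ be a dyadic arc with $|J|\le L$ and $|E_\omega\cap J|\ge|J|/4$. It lies in a single dyadic arc of length $L$. So on $J$ the function $(F-R)(\omega,\cdot)$ is a combination of at most $2m+2$ exponentials. By Lemma \ref{lem:turan} and the triangle inequality,
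\[
\int_J|F|^2\,d\theta\le e^{Cm}\Big(\int_{E_\omega\cap J}|F|^2\,d\theta+\int_J|R|^2\,d\theta\Big).
\]
Suppose $D\subset Q$ is a measurable set whose fibers are disjoint unions of such arcs. Summing over the arcs, integrating over $\omega$ and using \eqref{eq:R}, we find that
\begin{equation}\label{eq:D}
\int_D|F|^2\,d\mu\le e^{Cm}\mathcal E\le\Big(\frac2{\mu(E)}\Big)^C\mathcal E .
\end{equation}

{\it Step 4: the case $\tau=1$.} Here $U=\Omega''\times\T$ for an event $\Omega''$ with $\Prob(\Omega'')\ge\mu(E)/2$, and $\T$ is solid for every $\omega\in\Omega''$. So \eqref{eq:D} applies with $D=U$. Since $\int_U|F|^2\,d\mu\ge\Prob(\Omega'')\,s(F)^2$, alternative (a) holds.

{\it Step 5: the case $\tau<1$.} By the maximality of $\tau$, we have $\mu(E\cap\{0<\ell\le\tau\})>\mu(E)/2$. For each $\omega$, take the dyadic parents of all maximal solid arcs of length at most $\tau$. Let $D_\omega$ be their union. This defines a measurable set $D$, and $D_\omega$ is the disjoint union of those parents that are maximal under inclusion. Each parent $J$ has length at most $2\tau=L$. It has a solid child, but it is not itself solid. Hence
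\[
\frac{|J|}4\le\frac{(1-\eta)|J|}2\le|E_\omega\cap J|<(1-\eta)|J| .
\]
The lower bound shows that \eqref{eq:D} applies and that $D\subset\Omega'\times\T$. The upper bound gives $\mu(D\setminus E)\ge\eta\mu(D)$. Since $D$ contains $\{0<\ell\le\tau\}$, we also have $\mu(D)\ge\mu(E)/2$. Thus $E':=E\cup D$ satisfies alternative (b).
\end{proof}

\section{Proof of lemmas}\label{app:lem}

\subsection{Proof of Lemma \ref{lem:annih}}

We first show that many functions in $\calH$ cannot all be small on the same set unless they are almost dependent.

\begin{lemma}\label{lem:dim}
Suppose Assumption \ref{ass:conc} holds. Let $A\subset Q$ have measure $\alpha>0$, and let $\psi_1,\dots,\psi_r\in\calH$ with $r\ge K\log(4/\alpha)$. Then there is a unit vector $v\in\C^r$ such that
\[
\Big\|\sum_{i=1}^rv_i\psi_i\Big\|_{L^2(Q)}^2\le\frac4\alpha\sum_{i=1}^r\int_A|\psi_i|^2\,d\mu .
\]
\end{lemma}

\begin{proof}
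This is clear if the $\psi_i$ are linearly dependent. Otherwise, let $g_1,\dots,g_r$ be an orthonormal basis of their span. The set where $\sum_i|g_i|^2<r/2$ has measure at most $2e^{-r/K}\le\alpha/2$. Hence $\int_A\sum_i|g_i|^2\,d\mu\ge r\alpha/4$, and some basis element $g$ has $\int_A|g|^2\,d\mu\ge\alpha/4$. Write $g=\sum_iv_i'\psi_i$. By the Cauchy--Schwarz inequality,
\[
\frac\alpha4\le\|v'\|_2^2\sum_{i=1}^r\int_A|\psi_i|^2\,d\mu .
\]
Take $v=v'/\|v'\|_2$. Then $\|\sum_iv_i\psi_i\|_{L^2(Q)}=1/\|v'\|_2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:annih}]
Fix $t\in[0,\eta\tau/m]$, and let $1\le j\le m$. Since $jt\le\eta\tau$, translation by $jt$ moves at most a fraction $\eta$ of a dyadic arc of length $\tau$ out of that arc. Therefore
\[
\mu\{x\in U\colon x+jt\notin E\}
\le\mu\{x\in U\colon x+jt\notin U\}+\mu(U\setminus E)\le2\eta\mu(U).
\]
For $x\in U$, let $B(x):=\{1\le j\le m\colon x+jt\notin E\}$. The mean of $|B(x)|$ over $U$ is at most $2\eta m$. So $|B(x)|\le4\eta m$ on a subset of $U$ of measure at least $\mu(U)/2\ge\mu(E)/4$.

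By \eqref{eq:eta}, the number of subsets of $\{1,\dots,m\}$ with at most $4\eta m$ elements is at most
\[
(4\eta)^{-4\eta m}(1+4\eta)^m\le\Big(\frac e{4\eta}\Big)^{4\eta m}\le e^{m/(8K)} .
\]
Hence $B(x)$ equals one fixed such subset for all $x$ in a set $A$ of measure $\alpha\ge\frac14\mu(E)e^{-m/(8K)}$. Let $j_0,\dots,j_r$ list the complement of this subset. Then
\[
A+j_it\subset E\quad\text{for } 0\le i\le r,
\qquad\text{and}\qquad r\ge\frac m2-1\ge\frac m4 .
\]
By \eqref{eq:m},
\[
\log\frac4\alpha\le\log\frac{16}{\mu(E)}+\frac m{8K}\le\frac m{4K}.
\]
In particular, $r\ge K\log(4/\alpha)$ and $4/\alpha\le e^{m/4}$.

For $1\le i\le r$, put $\psi_i(x):=F(x+j_it)-F(x+j_0t)$. The constant term $b$ cancels, so $\psi_i\in\calH$. Since $\mu$ is invariant under translation, $\int_A|\psi_i|^2\,d\mu\le4\mathcal E$. Let $v$ be the vector given by Lemma \ref{lem:dim}, and put
\[
P_0(z):=\sum_{i=1}^rv_i\,(z^{j_i}-z^{j_0})\in\calP(m).
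\]
Then $\|P_0\|\ge1$ and $\sum_iv_i\psi_i=\sum_{k\in\Lambda}a_kP_0(e(tk))\varphi_k$. Consequently,
\[
\sum_{k\in\Lambda}|a_k|^2|P_0(e(tk))|^2\le\frac4\alpha\cdot4r\mathcal E\le4m\,e^{m/4}\mathcal E\le e^m\mathcal E .
\]
Take $P=P_0/\|P_0\|$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:local}}

\begin{proof}
Let $p_k$ be the functions given by Proposition \ref{prop:clump}. For $x=(\omega,\theta)\in Q$, put
\[
p_x(y):=b(\omega)+\sum_{k\in\Lambda}a_k\varphi_k(x)\,p_k(y).
\]
The sum has finitely many nonzero terms, and $0\in\Gamma$. So $p_x$ lies in the span of $\{e(\gamma\,\cdot)\}_{\gamma\in\Gamma}$, and this span is invariant under translation. For fixed $y$, the identity
\[
F(x+y)-p_x(y)=\sum_{k\in\Lambda}a_k\varphi_k(x)\,\big(e(ky)-p_k(y)\big)
\]
holds in $L^2(Q)$. By orthonormality and Proposition \ref{prop:clump}, for $|y|\le L$,
\begin{equation}\label{eq:fixedy}
\int_Q|F(x+y)-p_x(y)|^2\,d\mu(x)\le e^{4\pi L/h}\sum_{k\in\Lambda}|a_k|^2\,\Theta_\Gamma(k)^2 .
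\end{equation}
Let $I$ be a dyadic arc of length $L$, and let $x=(\omega,\theta)$ with $\theta\in I$. Then $I\subset\theta+[-L,L]$. The orthogonal projection is the best approximation in $L^2(I)$, so
\[
\int_I|R(\omega,\cdot)|^2\le\int_{-L}^L|F(x+y)-p_x(y)|^2\,dy .
\]
Average this over $\theta\in I$, sum over $I$, and integrate over $\omega$. The result is
\[
\int_Q|R|^2\,d\mu\le\frac1L\int_{-L}^L\int_Q|F(x+y)-p_x(y)|^2\,d\mu(x)\,dy,
\]
and \eqref{eq:fixedy} completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:turan}}

\begin{proof}
The Tur\'an--Nazarov inequality \cite[Chapter 1]{Nazarov} states that there is an absolute constant $C_0\ge1$ with the following property. If $p$ is a combination of at most $n$ exponentials $e(\gamma\,\cdot)$ with real $\gamma$, $J$ is an interval, and $S'\subset J$ has positive measure, then
\[
\sup_J|p|\le\Big(\frac{C_0|J|}{|S'|}\Big)^{n-1}\sup_{S'}|p| .
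\]
Let $S'$ be the subset of $S$ on which $|p|^2\le\frac2{|S|}\int_S|p|^2$. By Markov's inequality, $|S'|\ge|S|/2\ge|J|/8$. Therefore
\[
\int_J|p|^2\le|J|\,(8C_0)^{2n-2}\,\frac2{|S|}\int_S|p|^2\le8\,(8C_0)^{2n-2}\int_S|p|^2 .\qedhere
\]
\end{proof}

\end{document}
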